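\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}
\title{An elementary solution to a problem about Mahler functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ and $\ell$ be multiplicatively independent integers. Adamczewski and Bell proved that,
in characteristic zero, the only power series that are both $k$-Mahler and $\ell$-Mahler are
the rational ones. We give a short proof of this theorem that uses only linear algebra and the
existence of a power of $k$ and a power of $\ell$ with ratio close to $1$.
The proof is valid over every field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Functional equations relating $F(x)$ to $F(x^k)$ entered number theory in 1929, when
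Mahler \cite{Mah} used them to prove the transcendence of values of series such as
$\sum_{n\geq 0}x^{2^n}$. The linear ones were later found to govern the generating series of
automatic sequences. Given a field $K$ and an integer $k\geq 2$, a series $F(x)\in K[[x]]$ is
called \emph{$k$-Mahler} if
\begin{equation}\label{eq: mahler}
p_{-1}(x)+\sum_{i=0}^n p_i(x)F(x^{k^i})=0
\end{equation}
for some $n\geq 0$ and some $p_{-1},p_0,\ldots,p_n\in K[x]$ that are not all zero.

Two integers $k,\ell\geq 2$ are \emph{multiplicatively independent} when $\log\ell/\log k$ is
irrational. Loxton and van der Poorten conjectured that, for such a pair, no irrational series
over a number field is both $k$- and $\ell$-Mahler (see \cite{vdP}). Adamczewski and Bell
\cite{AB} proved this over all fields of characteristic zero. They reduce the problem to
Cobham's theorem on finite automata, by means of a local--global principle, asymptotic
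estimates at roots of unity, and Chebotarev's density theorem.

A much shorter proof, the simplest earlier one that we know, is due to Sch\"afke and Singer
\cite{SS1,SS2}; see also de Shalit and Guti\'errez \cite{dSG}. Working over $\mathbb C$, they
show that $F$ converges and set $x=e^t$ to obtain a consistent pair of $q$-difference systems.
The local classification of such systems lets them pass to constant coefficients. They then
continue $F$ across the unit circle with the help of a Fourier expansion, and finally bound its
growth at infinity. For algebraic coefficients, a third proof comes from the transcendence
theory of Mahler functions in several variables developed by Adamczewski and Faverjon \cite{AF1}.

\medskip

The purpose of this paper is to give an elementary proof of the following statement.

\begin{thm}\label{thm: main}
Let $K$ be any field and let $k,\ell\geq 2$ be multiplicatively independent integers.
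The series in $K[[x]]$ that are both $k$- and $\ell$-Mahler are exactly the rational ones.
\end{thm}

Some remarks on the statement and its proof are in order.

\begin{itemize}
\item[$\bullet$] In characteristic zero, this is the main theorem of \cite{AB}. We have not found
the case of positive characteristic in the literature.

\medskip

\item[$\bullet$] The proof is contained in Sections \ref{sec: iter}--\ref{sec: main}. It involves
no convergence, analytic continuation, classification of difference systems, change of ground
field, or automata. Apart from linear algebra, the only fact we quote is Kronecker's theorem in
dimension one: \emph{if $\theta$ is irrational, the fractional parts of
$\theta,2\theta,3\theta,\ldots$ are dense in $[0,1]$} \cite[Chapter XXIII]{HW}.

\medskip

\item[$\bullet$] The idea of comparing two nearly equal powers of $k$ and $\ell$ and exploiting
their small nonzero difference is taken from Krebs's proof of Cobham's theorem \cite{Kr}.
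Iterating several Mahler equations up to powers of comparable size is also familiar in
Mahler's method \cite{Ni,AF1}, and our auxiliary polynomial is a variant of Hermite's
simultaneous approximations. The ingredient that we believe to be new is
Theorem \ref{thm: norel}, a statement about arbitrary power series.
\end{itemize}

\medskip

Section \ref{sec: cobham} recalls the link with Cobham's theorem, and Section \ref{sec: strategy}
gives the plan of the proof. Its three steps occupy Sections \ref{sec: iter}, \ref{sec: norel}
and \ref{sec: main}. Section \ref{sec: disjoint} records a stronger conclusion that the same
argument yields.

\section{Relation to finite automata and Cobham's theorem}\label{sec: cobham}

A set $\mathcal N\subseteq\mathbb N$ is \emph{$k$-automatic} if some finite automaton recognizes
the base-$k$ expansions of its elements. Cobham \cite{Cob} proved that a set that is automatic in
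two multiplicatively independent bases is eventually periodic.

As explained in \cite[Section 2]{AB}, this follows from Theorem \ref{thm: main}. The series
$\sum_{n\in\mathcal N}x^n$ of a $k$-automatic set is $k$-Mahler \cite[Theorem 1]{Bec}, and a
rational series with coefficients in $\{0,1\}$ has eventually periodic coefficients. Like the
proof of Sch\"afke and Singer, ours does not use Cobham's theorem, and so it reproves it.

Krebs \cite{Kr} chooses close powers $M$ of $k$ and $N$ of $\ell$. Since the automata have
finitely many states, he obtains local periods that are small multiples of $N-M$, and he glues
these together. A general Mahler function has no finite set of states. Below, the part of the
local periods is played by a single polynomial in $x^{N-M}$, found by linear algebra, and no
gluing is needed.

\section{Plan of the proof of Theorem \ref{thm: main}}\label{sec: strategy}

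Suppose that $F(x)$ is both $k$- and $\ell$-Mahler.

\medskip

\noindent{\bf Step 1.} For every power $M$ of $k$, iterating the $k$-Mahler equation expresses
$F(x)$ as a combination of $f_1(x^M),\ldots,f_d(x^M)$ with rational coefficients of degree
$O(M)$. Here $f_1=1,f_2,\ldots,f_d$ are fixed linearly independent series. In the same way,
$F(x)$ is a combination of $g_1(x^N),\ldots,g_e(x^N)$ for every power $N$ of $\ell$.

\medskip

\noindent{\bf Step 2.} If $u$ and $v$ are independent variables, the products $f_i(u)g_j(v)$ are
linearly independent. We show that the substitution $u=x^M$, $v=x^N$ creates no relation of
degree $O(M)$ among them when $N/M$ is slightly larger than $1$. To do so, we multiply a
supposed relation by an auxiliary polynomial that isolates one of its coefficients between two
gaps.

\medskip

\noindent{\bf Step 3.} We choose $N/M$ slightly larger than $1$ and equate the two expressions
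for $F(x)$. By Step 2, they can only involve $f_1=g_1=1$, so $F(x)$ is rational.

\section{Preliminary iteration of Mahler equations}\label{sec: iter}

This section puts Equation (\ref{eq: mahler}) in the form that we need. The argument is
standard; compare \cite[Section 4]{AB} and \cite[Lemma 2]{SS2}.

\begin{prop}\label{prop: iter}
Let $F(x)\in K[[x]]$ be $k$-Mahler. There exist an integer $c\geq 1$ and series
$f_1=1,f_2,\ldots,f_d\in K[[x]]$, linearly independent over $K(x)$, with the following property.
For every power $M$ of $k$, there are polynomials $a,P_1,\ldots,P_d\in K[x]$ of degree at most
$cM$, with $a\neq 0$, such that
$$
a(x)F(x)=\sum_{i=1}^d P_i(x)f_i(x^M)\,.
$$
\end{prop}

\begin{proof}
Let $V\subseteq K((x))$ be the $K(x)$-vector space spanned by $1$ and the series $F(x^{k^i})$,
$i\geq 0$. It is stable under $x\mapsto x^k$. In (\ref{eq: mahler}) some $p_i$ with $i\geq 0$ is
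nonzero, so we may assume that $p_n\neq 0$. Substituting $x,x^k,x^{k^2},\ldots$ for $x$ in this
equation shows that $V$ is spanned by $1$ and the $F(x^{k^i})$ with $i<n$. From this family we
extract a basis $f_1=1,f_2,\ldots,f_d$.

The series $f_1(x^k),\ldots,f_d(x^k)$ are again linearly independent over $K(x)$. Indeed, suppose
that $\sum_i R_i(x)f_i(x^k)=0$ with $R_i\in K[x]$, and write
$R_i(x)=\sum_{j=0}^{k-1}x^jR_{i,j}(x^k)$. Sorting exponents modulo $k$ gives
$\sum_i R_{i,j}(x)f_i(x)=0$ for each $j$, so all the $R_{i,j}$ vanish.

The $f_i(x^k)$ therefore form a second basis of $V$. Set $\mathbf f:=(f_1,\ldots,f_d)^T$.
After clearing denominators, we have
$$
a_0(x)F(x)=B(x)\mathbf f(x)\quad\mbox{and}\quad a_1(x)\mathbf f(x)=A(x)\mathbf f(x^k)\,,
$$
where $a_0,a_1\in K[x]$ are nonzero, and the row $B$ and the square matrix $A$ have entries in
$K[x]$. Let $c\geq 1$ be an integer bounding the degrees of all these polynomials. For $M=k^r$,
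iteration gives
$$
a_0(x)\Big(\prod_{i=0}^{r-1}a_1(x^{k^i})\Big)F(x)
=B(x)A(x)A(x^k)\cdots A(x^{k^{r-1}})\,\mathbf f(x^M)\,.
$$
The polynomial coefficients on both sides have degree at most
$c+c(1+k+\cdots+k^{r-1})\leq cM$.
\end{proof}

\section{Non-existence of relations of small degree}\label{sec: norel}

The result of this section is the core of the proof. No functional equation is assumed in it.

\begin{thm}\label{thm: norel}
Let $f_1,\ldots,f_d$ and $g_1,\ldots,g_e$ be two families in $K[[x]]$, each linearly independent
over $K(x)$, and let $c\geq 1$ be an integer. There exists $\varepsilon>0$ with the following
property. If $M$ and $N$ are positive integers with $M<N<(1+\varepsilon)M$, and if
\begin{equation}\label{eq: rel}
\sum_{i,j}R_{i,j}(x)f_i(x^M)g_j(x^N)=0
\end{equation}
for polynomials $R_{i,j}\in K[x]$ of degree at most $cM$, then all the $R_{i,j}$ are zero.
\end{thm}

We need two lemmas about series in two variables.

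\begin{lem}\label{lem: indep}
The series $f_i(u)g_j(v)\in K[[u,v]]$ are linearly independent over $K[u,v]$.
\end{lem}

\begin{proof}
A linear relation among them can be written as a finite sum
$$
\sum_{j,n}\Big(\sum_i S_{i,j,n}(u)f_i(u)\Big)\,v^ng_j(v)=0\,,\qquad S_{i,j,n}\in K[u]\,.
$$
The series $v^ng_j(v)$ are linearly independent over $K$. Taking the coefficient of each power
of $u$, we see that every inner sum vanishes. Hence all the $S_{i,j,n}$ are zero.
\end{proof}

\begin{lem}\label{lem: gap}
Let $\Phi_1,\ldots,\Phi_s\in K[[u,v]]$ be linearly independent over $K[u,v]$, and let $c\geq 1$ be
an integer. There exist $\Lambda\in K[u,v]$, an integer $H>c$, and a nonzero homogeneous
polynomial $\Delta\in K[u,v]$ of degree $H$ such that none of the series
$$
\Psi_1:=\Lambda\Phi_1-\Delta\,,\qquad \Psi_2:=\Lambda\Phi_2\,,\qquad\ldots\,,\qquad
\Psi_s:=\Lambda\Phi_s
$$
contains a monomial whose total degree lies in $[H-c,H+c]$.
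\end{lem}

\begin{proof}
Let $t$ be an indeterminate and set $L:=K(t)$. Putting $v=tu$, we view $K[[u,v]]$ as a subring
of $L[[u]]$. The homogeneous part of degree $m$ of a series then becomes its term in $u^m$.
Finitely many elements of $L[u]$ can always be brought into $K[u,v]$ by multiplying them by
$D(t)u^h$, where $D\in K[t]\setminus\{0\}$ is a common denominator and $h$ is any large integer.
In particular, the $\Phi_j$ remain linearly independent over $L[u]$. Thus the series
\begin{equation}\label{eq: family}
u^i\Phi_j\qquad(0\leq i\leq 2c,\ \ 1\leq j\leq s)
\end{equation}
are linearly independent over $L$. Let $E$ be their $L$-span. The finite-dimensional spaces
$E\cap u^{n+1}L[[u]]$ decrease with $n$ and have zero intersection, so one of them is zero.
For this $n$, the series (\ref{eq: family}) are linearly independent modulo $u^{n+1}$.

Consequently, some linear form
$$
\sum_{m\geq 0}y_mu^m\longmapsto\lambda_0y_0+\cdots+\lambda_ny_n\qquad(\lambda_m\in L)
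$$
takes the value $1$ at $u^c\Phi_1$ and vanishes at all the other series (\ref{eq: family}).
Its value at a series $Y$ is the coefficient of $u^n$ in $\Lambda_0Y$, where
$\Lambda_0:=\sum_{m=0}^n\lambda_mu^{n-m}$. So, for $0\leq i\leq 2c$, the coefficient of $u^{n-i}$
in $\Lambda_0\Phi_j$ is $1$ if $(i,j)=(c,1)$ and is $0$ otherwise.

Choose $D\neq 0$ and $h$ such that $\Lambda:=D(t)u^h\Lambda_0$ lies in $K[u,v]$ and
$H:=n-c+h$ exceeds $c$. Among the homogeneous parts of $\Lambda\Phi_1,\ldots,\Lambda\Phi_s$ with
degree in $[H-c,H+c]$, exactly one is nonzero, namely the part $\Delta:=D(t)u^H$ of
$\Lambda\Phi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: norel}]
List the products $f_i(u)g_j(v)$ as $\Phi_1,\ldots,\Phi_s$, so that (\ref{eq: rel}) reads
$$
\sum_{j=1}^sR_j(x)\Phi_j(x^M,x^N)=0\,,\qquad \deg R_j\leq cM\,.
$$
It suffices to find an $\varepsilon$ that forces $R_1=0$. Indeed, any of the products can be
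listed first, and we then take the least of the $s$ values of $\varepsilon$ so obtained.

By Lemma \ref{lem: indep}, we may apply Lemma \ref{lem: gap}. The resulting $\Lambda$, $H$ and
$\Delta$ do not depend on $M$, $N$ or the $R_j$. We take $\varepsilon:=1/H$, so that
$0<H(N-M)<M$. Multiplying the relation by $\Lambda(x^M,x^N)$ gives
\begin{equation}\label{eq: isolate}
R_1(x)\Delta(x^M,x^N)=-\sum_{j=1}^sR_j(x)\Psi_j(x^M,x^N)\,.
\end{equation}
A monomial of total degree $m$ in $u,v$ becomes a power $x^\nu$ with $mM\leq\nu\leq mN$, and
$mN<(m+1)M$ whenever $m\leq H$. This locates the exponents in (\ref{eq: isolate}).

\begin{itemize}
\item[$\bullet$] On the left, all exponents lie in the interval $\big[HM,(H+c+1)M\big)$.
\item[$\bullet$] On the right, a monomial of $\Psi_j$ of degree $m\leq H-c-1$ contributes only
exponents smaller than $(H-c)M+cM=HM$.
\item[$\bullet$] Every other monomial of $\Psi_j$ has degree $m\geq H+c+1$, and contributes only
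exponents that are at least $(H+c+1)M$.
\end{itemize}

The two sides of (\ref{eq: isolate}) thus have no exponent in common, so both are zero. Since
$N\neq M$, the monomials $u^{H-i}v^i$ of $\Delta$ become pairwise distinct powers
$x^{HM+i(N-M)}$. Hence $\Delta(x^M,x^N)\neq 0$, and so $R_1=0$.
\end{proof}

\section{Proof of Theorem \ref{thm: main}}\label{sec: main}

It remains to combine the two preceding sections.

\begin{proof}[Proof of Theorem \ref{thm: main}]
A rational series satisfies (\ref{eq: mahler}) with $n=0$, whatever the base.

Conversely, let $F(x)$ be both $k$- and $\ell$-Mahler. Proposition \ref{prop: iter} provides a
family $f_1=1,f_2,\ldots,f_d$ for the base $k$, a family $g_1=1,g_2,\ldots,g_e$ for the base
$\ell$, and a constant $c$ that we may take to be the same for both. Let $\varepsilon$ be given by
Theorem \ref{thm: norel} for these two families and the constant $3c$. We may assume that
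$\varepsilon\leq 1$.

Since $\theta:=\log\ell/\log k$ is irrational, there is an integer $n\geq 1$ such that
$$
0<n\theta-\lfloor n\theta\rfloor<\log(1+\varepsilon)/\log k\,.
$$
Then $M:=k^{\lfloor n\theta\rfloor}$ and $N:=\ell^n$ satisfy $M<N<(1+\varepsilon)M\leq 2M$.
By Proposition \ref{prop: iter},
$$
a(x)F(x)=\sum_{i=1}^dP_i(x)f_i(x^M)\quad\mbox{and}\quad
b(x)F(x)=\sum_{j=1}^eQ_j(x)g_j(x^N)\,,
$$
where $ab\neq 0$, the polynomials $a$ and $P_i$ have degree at most $cM$, and the polynomials $b$
and $Q_j$ have degree at most $cN$. Eliminating $F$ gives
$$
(bP_1-aQ_1)+\sum_{i=2}^d bP_i\,f_i(x^M)-\sum_{j=2}^e aQ_j\,g_j(x^N)=0\,.
$$
As $f_1=g_1=1$, this is a relation of the form (\ref{eq: rel}), and its coefficients have degree
at most $cM+cN\leq 3cM$. By Theorem \ref{thm: norel}, they all vanish. Hence $P_i=0$ for
$i\geq 2$, and $F=P_1/a$ is rational.
\end{proof}

\section{A complement on linear disjointness}\label{sec: disjoint}

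The proof above used Theorem \ref{thm: norel} only for products in which one factor is $1$.
Using all the products gives the following statement. In characteristic zero, results of this
kind were obtained by Adamczewski, Dreyfus, Hardouin and Wibmer \cite{ADHW} through difference
Galois theory. Over $\overline{\mathbb Q}$, Adamczewski and Faverjon \cite{AF2} proved linear
disjointness for any number of bases, using transcendence theory.

\begin{thm}
Let $K$ be any field and let $k,\ell\geq 2$ be multiplicatively independent integers. Let
$F_1,\ldots,F_m\in K[[x]]$ be $k$-Mahler and let $G_1,\ldots,G_n\in K[[x]]$ be $\ell$-Mahler.
If each of these two families is linearly independent over $K(x)$, then so are the $mn$ products
$F_iG_j$.
\end{thm}

\begin{proof}
Write the two families as columns $\mathbf F$ and $\mathbf G$, and suppose that
$\mathbf F^TC\,\mathbf G=0$ for a matrix $C$ over $K[x]$. In the proof of
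Proposition \ref{prop: iter}, take for $V$ the sum of the spaces attached to $F_1,\ldots,F_m$. The
only change is that $B$ now has $m$ rows. Do the same for $\mathbf G$. We obtain an integer
$c\geq 1$ and columns $\mathbf f$ and $\mathbf g$, each with linearly independent entries, such
that for all powers $M$ of $k$ and $N$ of $\ell$ we can write
$$
a\,\mathbf F=P\,\mathbf f(x^M)\quad\mbox{and}\quad b\,\mathbf G=Q\,\mathbf g(x^N)\,.
$$
Here $a,b\in K[x]$ are nonzero, and $P$ and $Q$ are polynomial matrices of degrees at most $cM$
and $cN$. The independence of the $F_i$ and of the $G_j$ shows that $P$ has rank $m$ and $Q$ has
rank $n$. We may assume that $c\geq\deg C$.

Now $\mathbf f(x^M)^T(P^TCQ)\,\mathbf g(x^N)=0$, and $P^TCQ$ has degree at most $4cM$ when
$N\leq 2M$. Choose $M$ and $N$ as in Section \ref{sec: main}, with $4c$ in place of $3c$.
Theorem \ref{thm: norel} gives $P^TCQ=0$. Since $P^T$ is injective and $Q$ is surjective over
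$K(x)$, we conclude that $C=0$.
\end{proof}

\end{document}
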